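\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\tS}{\widetilde S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}

\title{Uniformization of circle patterns on complex projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all circle patterns with interstices on complex projective surfaces of genus $g>1$. For a fixed combinatorial type and fixed admissible exterior intersection angles, the complex structure of the surface and the conformal structures of the interstices can be prescribed arbitrarily, and they determine the pattern. In particular the Kojima--Mizushima--Tan conjecture holds. The corresponding theorem for ideal patterns answers a question of Schlenker and Yarmola.
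\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g>1$, with universal cover $\tS$ and deck group $\Gamma$. A complex projective structure $\sigma$ on $S$ has a developing map $\dev:\tS\to\widehat{\mathbb C}$ and an underlying complex structure $X(\sigma)$ in the Teichm\"uller space $T(S)$. The marked projective structures form a manifold $P(S)$ of real dimension $12g-12$, and exactly one structure over each point of $T(S)$ comes from a hyperbolic metric. A \textbf{disk} of $\sigma$ is an open subset of $\tS$ which $\dev$ maps homeomorphically onto a round disk. It is \textbf{bounded} if its closure is compact.

Let $G$ be the $1$-skeleton of a cellular decomposition $\mathscr D$ of $S$, with sets of vertices, edges and faces $V,E,F$. A tilde denotes the lift to $\tS$. We always assume that the closed faces of $\widetilde{\mathscr D}$ are embedded polygons. Let $\Theta:E\to[0,\pi)$ be a function.

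\begin{definition}\label{D-pattern}
A \textbf{circle pattern of type} $(G,\Theta)$ on $(S,\sigma)$ is an equivariant family of bounded disks $D_i$, $i\in\widetilde V$, such that $\tS\setminus\bigcup D_i$ is a union of closed Jordan polygons $I_f$, $f\in\widetilde F$, called the \textbf{interstices}, with the following properties.
\begin{itemize}
\item[$(i)$] The sides of $I_f$ lie on the circles $\partial D_i$, where $i$ runs through the vertices of $f$ in cyclic order. The inner angle at the corner belonging to an edge $e$ is $\Theta(e)$.
\item[$(ii)$] Distinct interstices are disjoint, except that the two corners belonging to an edge with $\Theta(e)=0$ coincide.
\end{itemize}
\end{definition}

Thus $\Theta$ records the exterior intersection angles, and $\Theta\equiv0$ gives the circle packings with contact graph $G$. The conformal structures of a polygon with $m$ marked corners form a space $\mathbb R^{m-3}$. Let $T(G)\cong\mathbb R^{2|E|-3|F|}$ be the product of these spaces over $F$. The natural condition on the angles is
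\begin{itemize}
\item[\textbf{(Z)}] $\sum_{l=1}^s\Theta(e_l)<(s-2)\pi$ whenever $e_1,\dots,e_s$ form a simple closed path in $\widetilde G$.
\end{itemize}

For triangulations and non-obtuse angles, the patterns on hyperbolic surfaces were classified by Thurston \cite{Th}. After work of Brooks \cite{Br} on quadrilateral interstices and of He--Liu \cite{HL} on the sphere, Zhou \cite[Theorem 1.5]{Zh} obtained the following result.

\begin{theorem}[Zhou]\label{T-Zhou}
Assume \textbf{(Z)}. For each $\mathbf t\in T(G)$ there is exactly one pair consisting of a marked hyperbolic structure on $S$ and a circle pattern of type $(G,\Theta)$ on it whose interstices have the conformal structures $\mathbf t$.
\end{theorem}

In this theorem the complex structure of $S$ is dictated by the other data. Can it be prescribed as well, if all projective structures are allowed? Kojima, Mizushima and Tan \cite{KMT1,KMT2} conjectured that it can, in exactly one way, for packings with triangular interstices. They showed that these packings form a cell when the triangulation has one vertex. Schlenker--Yarmola \cite{SY} proved that the map to $T(S)$ is proper. Bonsante--Wolf \cite{BW} proved that the packings form a manifold of dimension $6g-6$ which is immersed in $P(S)$, and Schlenker \cite{Sc} extended this to ideal patterns. Lam \cite{La1,La2} settled the analogous problem on the torus. For $g>1$ the conjecture has remained open; see \cite{LL} for a recent account.

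We solve the problem for all interstices and all angles. Let $\cC(G,\Theta)$ be the space of pairs $(\sigma,\mathcal P)$, where $\sigma\in P(S)$ and $\mathcal P$ is a circle pattern of type $(G,\Theta)$ on $(S,\sigma)$.

\begin{theorem}\label{T-main}
Assume \textbf{(Z)}. For every $X\in T(S)$ and every $\mathbf t\in T(G)$ there is exactly one pair $(\sigma,\mathcal P)\in\cC(G,\Theta)$ such that $X(\sigma)=X$ and the interstices of $\mathcal P$ have the conformal structures $\mathbf t$. Moreover, $\cC(G,\Theta)$ is a smooth manifold and the map
\[
\cC(G,\Theta)\longrightarrow T(S)\times T(G)
\]
is a diffeomorphism. If \textbf{(Z)} fails, then $\cC(G,\Theta)$ is empty.
\end{theorem}

\begin{remark}
Zhou imposes the inequality in \textbf{(Z)} on the pseudo-Jordan paths, which are the closed paths bounding a simply connected region of $S$. Our proof of existence and uniqueness needs it only on such paths, so it applies under his hypothesis. The patterns of Theorem \ref{T-Zhou} form the graph of a map $T(G)\to T(S)$, of codimension $6g-6$ in $\cC(G,\Theta)$. We shall use that theorem only for $\Theta\equiv0$.
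\end{remark}

\begin{corollary}[The Kojima--Mizushima--Tan conjecture]
Let $G$ be the $1$-skeleton of a triangulation of $S$ such that $\widetilde G$ is a simple graph. The space of projective structures equipped with a circle packing with contact graph $G$ projects homeomorphically onto $T(S)$.
\end{corollary}

In an \textbf{ideal} circle pattern of type $(G,\Theta)$ every interstice is a point. Precisely, the disks are those of a Delaunay decomposition dual to $\mathscr D$, with angles $\theta=\pi-\Theta$ (see Section \ref{S-Del}). The next theorem answers a question of Schlenker--Yarmola \cite{SY}.

\begin{theorem}\label{T-ideal}
Assume that $\Theta:E\to(0,\pi)$ satisfies:
\begin{itemize}
\item[\textbf{(H1)}] $\sum_{l=1}^s\Theta(e_l)=(s-2)\pi$ if $e_1,\dots,e_s$ bound a face;
\item[\textbf{(H2)}] $\sum_{l=1}^s\Theta(e_l)<(s-2)\pi$ for every other simple closed path in $\widetilde G$.
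\end{itemize}
Then the space of projective structures equipped with an ideal circle pattern of type $(G,\Theta)$ projects diffeomorphically onto $T(S)$.
\end{theorem}

Here we rely on the theorem of Bobenko--Springborn \cite[Theorem 4]{BS}: under \textbf{(H1)} and \textbf{(H2)}, exactly one such pair has a hyperbolic structure.

The proofs rest on a Hermitian form $\cH$, obtained from Penner's expression for the Weil--Petersson form \cite{Pe}. An infinitesimal deformation which fixes $X$ splits into a motion $v$ of points and a change $w$ of projective structure. If the angles are fixed too, then $\cH(v)=\cH(w)$. We show that $\cH$ is positive on motions and negative on changes of structure, so both parts vanish. On the sphere, the positivity is due to David--Eynard \cite{DE}; see also \cite{CDE}. The negativity is a Hermitian counterpart of the theorem of Scannell--Wolf \cite{SW}, whose relevance was suggested in \cite{SY}. Lam \cite{La3} has studied the same symplectic form on spaces of circle patterns.

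Section 2 contains the necessary projective geometry. Section 3 treats the form $\cH$, and Section 4 proves Theorems \ref{T-ideal} and \ref{T-main}. Two computations are postponed to the appendices.

\section{Preliminaries}

\subsection{Disks}
Distances in $\tS$ refer to the hyperbolic metric of $X(\sigma)$. When $\sigma_n\to\sigma$, we identify $\tS$ with the unit disk $\mathbb D$ in such a way that the Fuchsian groups and the developing maps converge.

\begin{lemma}\label{L-disks}
\begin{itemize}
\item[$\langle a\rangle$] If two disks meet, then $\dev$ is injective on their union. Here a bounded disk may be replaced by its closure.
\item[$\langle b\rangle$] If $\sigma_n\to\sigma$ and $D_n$ are disks of $\sigma_n$ meeting a fixed compact set, then a subsequence converges to a point or to a disk of $\sigma$. If the limit is bounded, so are the diameters along this subsequence.
\end{itemize}
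\end{lemma}

\begin{proof}
Two round disks, open or closed, have connected intersection. Hence two branches of $\dev^{-1}$ which agree at one point of it agree on all of it. This proves $\langle a\rangle$.

For $\langle b\rangle$, we may assume that the developed disks converge to a point, a disk or the complement of a point. Apply $\langle a\rangle$ to $D_n$ and a small disk about a limit of points of $D_n$. In the first case $D_n$ shrinks to a point. In the other cases the inverse branches converge, by Montel's theorem, to a branch of $\dev^{-1}$, and Liouville's theorem excludes the third case. Finally, a bounded limit has its closure in a slightly larger bounded disk, which persists under perturbation and contains $D_n$ for large $n$.
\end{proof}

\subsection{Cores and tilings}
Let $K\subset\tS$ be closed and let $\Omega=\tS\setminus K$. A disk contained in $\Omega$ is called \textbf{empty}. Its \textbf{ideal points} are the points of its developed boundary at which $\dev^{-1}$ has no continuous extension with values in $\Omega$. Its \textbf{core} is the convex hull of the ideal points in the Poincar\'e metric of the disk. We use the following theorem of Thurston and Kulkarni--Pinkall \cite{KP}.

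\begin{theorem}\label{T-KP}
Every empty disk lies in a maximal one. An empty disk is maximal if and only if it has at least two ideal points. The cores of the maximal empty disks partition $\Omega$.
\end{theorem}

A \textbf{plaque} is a closed convex region of a round disk bounded by complete geodesics. A \textbf{crescent} of angle $\theta$ is a projective copy of the sector $\{0\le\arg z\le\theta\}$. Its \textbf{vertices} are $0,\infty$ and its \textbf{leaves} are the rays. The disk of a leaf is the half-plane bisected by it.

\begin{lemma}\label{L-tiling}
Suppose that $\Omega$ has a locally finite tiling by plaques and crescents, which alternate and meet along entire sides, and that the angles of the crescents have a positive lower bound. Then the disks of the plaques and of the leaves embed in $\Omega$, and they are the maximal empty disks. Moreover:
\begin{itemize}
\item[$\langle a\rangle$] each point of such a disk is joined to the plaque or leaf by a path crossing a total angle less than $\pi/2$;
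\item[$\langle b\rangle$] a point of the disk of a plaque which lies beyond one of its sides belongs to the adjacent crescent or to the disk of the next plaque.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $\dev^{-1}$ over the disk, one tile at a time. The part of the disk beyond the initial leaf or side is a sector of angle $\pi/2$. Crossing a crescent lowers the angle of the remaining sector by the angle of the crescent. On entering a plaque, a sector of angle $\beta<\pi/2$ consists of the points of the plaque's disk, beyond the entering side, at distance less than $\operatorname{arsinh}\tan\beta$ from that side. Its part beyond any other side therefore lies in the sector of angle $\beta$ beyond that other side. Nothing remains once the total angle reaches $\pi/2$. This gives the embedding, $\langle a\rangle$ and $\langle b\rangle$. Each plaque or leaf lies in the core of its disk, so by Theorem \ref{T-KP} there are no other maximal disks.
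\end{proof}

If the plaques have finitely many sides and all tiles have compact closure in $\tS$, then these disks meet finitely many tiles and are bounded. We shall also use that equivariant tilings survive perturbations and limits, provided the tiles vary continuously and still fit along their sides and around their corners. Indeed, the surface glued from the tiles then maps to $S$ by a local homeomorphism of degree one.

\subsection{Delaunay decompositions}\label{S-Del}
Take $K=W$, a nonempty union of finitely many orbits. We call $W$ \textbf{filling} if every empty disk is bounded. By Lemma \ref{L-disks}$\langle b\rangle$, the diameters of the empty disks are then uniformly bounded, and this persists when $\sigma$ and $W$ are perturbed.

For a filling set all ideal points belong to $W$. The cores are ideal polygons, called \textbf{faces}, and geodesics. The geodesics sweep out crescents of angles $\theta_e\in(0,\pi)$ between adjacent faces. Collapsing the crescents to edges gives the \textbf{Delaunay decomposition}, a cellular decomposition with vertex set $W$. A \textbf{Delaunay triangulation} is obtained by adding diagonals, on which we put $\theta_e=0$. Up to sign and a constant, $\theta_e$ is the argument of the cross ratio of the two triangles at $e$. By Lemma \ref{L-disks}$\langle b\rangle$, only finitely many triangulations are Delaunay near a given filling set, and being Delaunay passes to filling limits.

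For $A\subset W$ let $\theta(\partial A)$ be the sum of $\theta_e$ over the edges with exactly one endpoint in $A$. The angles satisfy:
\begin{itemize}
\item[\textbf{(A1)}] $\theta(\partial A)=2\pi$ if $A$ is a single point;
\item[\textbf{(A2)}] $\theta(\partial A)>2\pi$ if $A$ is finite and has at least two points;
\item[\textbf{(A3)}] every closed curve which avoids the vertices and is essential in $S$ crosses an edge with $\theta_e>0$.
\end{itemize}
The first two are \textbf{(H1)} and \textbf{(H2)} for the dual decomposition; their necessity is proved in \cite{SY}. The third holds because the faces are polygons. For a triangulation $\tau$, let $\cA(\tau)$ be the convex set of functions with values in $[0,\pi)$ which satisfy these three conditions. If $\theta\in\cA(\tau)$, the edges dual to those with $\theta_e=0$ form a forest in $S$. Hence the edges with $\theta_e>0$ still form a cellular decomposition.

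\subsection{Grafting}
Thurston's grafting map $(Y,\lambda)\mapsto\Gr_\lambda Y$ is a homeomorphism $T(S)\times\mathcal{ML}(S)\to P(S)$; see \cite{KT}. For each $\lambda$, the map $Y\mapsto X(\Gr_\lambda Y)$ is a homeomorphism of $T(S)$ \cite{SW}. By invariance of domain,
\begin{equation}\label{E-SW}
P(S)\to T(S)\times\mathcal{ML}(S),\qquad \sigma\mapsto(X(\sigma),\lambda(\sigma)),
\end{equation}
is a homeomorphism. If $\lambda=t\gamma$ is a weighted simple closed curve, then $\tS$ is tiled as in Lemma \ref{L-tiling}, with $K=\emptyset$ and crescents of angle $t$.

Call $\Gr_{t\gamma}Y$ \textbf{thin} if $\gamma$ is nonseparating, $t>0$ and
\[
t+\arctan\sinh(\diam Y)<\pi/2.
\]
Nonseparating curves are dense among projective measured laminations \cite{FLP}. So every $\lambda$ is a limit of laminations $t_k\gamma_k$ with distinct nonseparating $\gamma_k$, and then $t_k\to0$. Therefore thin structures are dense in $P(S)$.

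\begin{lemma}\label{L-thin}
Let $\sigma=\Gr_{t\gamma}Y$ be thin. Let $\Gamma'\subset\Gamma$ define a finite cover in which $\gamma$ has connected preimage. Then every orbit $\Gamma'z$ is filling.
\end{lemma}

\begin{proof}
The point $z$ lies in a crescent, or in a plaque within distance $\diam Y$ of a crescent. By thinness it lies in the disk of every leaf of that crescent. The group $\Gamma'$ permutes the crescents transitively, and the disk of a plaque is also the disk of its boundary leaves. Hence every maximal disk $D_0$ of $\tS$ meets $\Gamma'z$.

The stabilizer of $D_0$ in $\Gamma'$ is a convex cocompact Fuchsian group, possibly cyclic, whose limit set is the set of ideal points of $D_0$. These are conical limit points, so every horodisk of $D_0$ at an ideal point meets $\Gamma'z$. An unbounded disk contains such a horodisk of some $D_0$.
\end{proof}

For a hyperbolic structure the same horodisk argument shows that every orbit is filling.

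\begin{lemma}\label{L-bound}
Let $\sigma_n$ be projective structures such that $X(\sigma_n)$ converges. Suppose that for each $\eta\in\Gamma$ there is $m$ with the following property: for every $n$, some point $x$ is joined to $\eta x$ by a chain of at most $m$ closed bounded disks of $\sigma_n$. Then $\sigma_n$ has a convergent subsequence.
\end{lemma}

\begin{proof}
Enlarge the disks slightly, so that the open disks form a chain. This chain persists when $\sigma_n$ is replaced by a nearby grafting along a weighted simple closed curve $\lambda$. By Lemma \ref{L-tiling}$\langle a\rangle$, two points of one disk are joined by a path of transverse measure less than $\pi$. Thus $i(\lambda,\eta)\le m\pi$, and by continuity $i(\lambda(\sigma_n),\eta)\le m\pi$. So $\lambda(\sigma_n)$ stays in a compact set, and (\ref{E-SW}) applies.
\end{proof}

\subsection{Two estimates for crescents}
A crescent with vertices $a,b\in\tS$ is \textbf{tame} if its interior projects injectively to $S$ and is covered by bounded disks whose boundaries pass through $a$ and $b$. Delaunay crescents are tame.

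\begin{lemma}\label{L-length}
Suppose that the Schwarzian derivative of $\dev:\mathbb D\to\widehat{\mathbb C}$ has hyperbolic norm at most $M$. Then the vertices of a tame crescent $Q$ of angle $\theta$ satisfy $d(a,b)\le C(M,g)/\theta$.
\end{lemma}

\begin{proof}
We use a length--area argument. Normalize $\dev(a)=0$ and $\dev(b)=\infty$. Let $\rho$ be the ratio of $|dz/z|$ to the hyperbolic metric. For $x\in Q$ put $r=\min\{1,d(x,a),d(x,b)\}$. By the theorems of Nehari and Koebe, the ball of radius $r$ about $x$ contains a disk $B$ which contains the ball of radius $r/C$. By Lemma \ref{L-disks}$\langle a\rangle$, $\dev(B)$ omits $0$ and $\infty$. Its Poincar\'e metric therefore dominates $|dz/z|$, and $\rho(x)\le C/r$. Averaging the hyperbolic lengths of the leaves gives
\[
\theta\,d(a,b)\le\int_Q\rho\,dA\le C\Big(\operatorname{Area}(S)+2\int_{d(x,a)<1}\frac{dA}{d(x,a)}\Big).\qedhere
\]
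\end{proof}

\begin{lemma}\label{L-sector}
Let $\sigma_n\to\sigma$. Let $Q_n^1,\dots,Q_n^k$ be tame crescents with disjoint interiors, whose angles tend to $\theta^1,\dots,\theta^k$. Suppose that one vertex of each tends to $p\in\tS$ and the other tends to a point different from $p$. Then $\sum\theta^j\le2\pi$.
\end{lemma}

\begin{proof}
Let $B$ be a small disk about $p$. By Lemma \ref{L-disks}$\langle a\rangle$, the second vertices develop outside $\dev(B)$, and $Q_n^j\cap B$ develops onto the whole of $\dev(Q_n^j)\cap\dev(B)$. In the limit we obtain curvilinear sectors at $p$ with angles $\theta^j$ and disjoint interiors.
\end{proof}

\section{A Hermitian form}

\subsection{Definition and an identity}
Let $W$ be filling, with a Delaunay triangulation $\tau$. A \textbf{jet field} $u$ assigns to each point of $W$ the $1$-jet of a holomorphic vector field. A \textbf{M\"obius field} is the pull-back by $\dev$ of a holomorphic vector field on $\widehat{\mathbb C}$. We call $u$ \textbf{quasi-invariant} if each element of $\Gamma$ changes it by a M\"obius field. In a projective coordinate put
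\begin{equation}\label{E-a}
a^u_{12}=\frac{u(z_1)-u(z_2)}{z_1-z_2}-\frac{u'(z_1)+u'(z_2)}2 .
\end{equation}
This is the logarithmic variation of the M\"obius invariant $(z_1-z_2)/\sqrt{\xi_1\xi_2}$, where $\xi_j$ is a tangent vector at $z_j$. So it is independent of the coordinate and vanishes on M\"obius fields. A quasi-invariant $u$ therefore gives a function $a^u$ on the edges of $\tau$ in $S$.

For functions $a,b$ on edges and an oriented triangle $T=(1,2,3)$, set
\begin{align*}
\omega_T(b,a)&=b_{12}(a_{23}-a_{31})+b_{23}(a_{31}-a_{12})+b_{31}(a_{12}-a_{23}),\\
\cH_T(a)&=\omega_T(\re a,\im a)=\im\big(\bar a_{12}a_{23}+\bar a_{23}a_{31}+\bar a_{31}a_{12}\big).
\end{align*}
Let $\omega$ be the sum of the alternating forms $\omega_T$ over the triangles in $S$. Then
\begin{equation}\label{E-shear}
\omega(b,a)=\sum_e b_e\,x_e(a),\qquad x_{12}(a)=a_{23}-a_{31}+a_{14}-a_{42},
\end{equation}
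where $(1,2,3)$ and $(2,1,4)$ are the triangles at the edge $12$. The number $x_e(a^u)$ is the logarithmic variation of the cross ratio at $e$. Define
\[
\cH_W(u)=\sum_T\cH_T(a^u)=\omega(\re a^u,\im a^u).
\]
By (\ref{E-shear}), changing the derivatives $u'$ by invariant amounts does not alter this sum. The same holds on any closed triangulated surface, such as the boundary of a tetrahedron.

\begin{lemma}\label{L-tetra}
Let $T=(z_1,z_2,z_3)$ be in positive order on the boundary of a round disk $D$, let $z$ be a fourth point, and let $u$ be a jet field on these points. Put
\[
\Delta(T,z)=\big(\cH_{(z,z_1,z_2)}+\cH_{(z,z_2,z_3)}+\cH_{(z,z_3,z_1)}-\cH_T\big)(a^u).
\]
If $z\in\partial D$, then $\Delta(T,z)=0$. If $z\in D$, then $\Delta(T,z)\ge0$, with equality only if the four values of $u$ are those of a M\"obius field.
\end{lemma}

\begin{proof}
Put $z=\infty$. Subtract a M\"obius field so that $u$ vanishes at $\infty,z_1,z_2$. Change the derivatives so that $u$ has zero jet at $\infty$ and $u'(z_j)=0$. Then $a^u$ vanishes on the edges at $\infty$, and
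\[
\Delta(T,z)=-\cH_T(a^u)=-|u(z_3)|^2\,\frac{\im\big(\overline{(z_1-z_3)}(z_2-z_3)\big)}{|z_1-z_3|^2|z_2-z_3|^2}.
\]
The Euclidean triangle $z_1z_2z_3$ is flat if $\infty\in\partial D$, and clockwise if $\infty\in D$.
\end{proof}

In particular $\cH_W$ does not depend on the choice of diagonals. It is therefore continuous in $(\sigma,W,u)$.

\begin{lemma}\label{L-identity}
Let $v$ be invariant, let $w$ be quasi-invariant, and put $u=v+w$. Then
\[
\cH_W(w)-\cH_W(v)=\omega\big(\im a^u,\ \re(a^v-a^w)\big).
\]
\end{lemma}

\begin{proof}
We claim that $\omega(a^v,a^w)=0$. Split $a^v$ into the contributions of the individual vertices. Fix a vertex, place it at $\infty$, and subtract a M\"obius field so that $w$ has zero jet there. The contribution $c$ of this vertex is supported on the edges $(\infty,z_j)$, where it has the form $c_j=\alpha z_j+\beta$. Put $a_j=-w'(z_j)/2$. For the triangle $T=(\infty,z_j,z_k)$, formula (\ref{E-a}) gives
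\[
\omega_T(c,a^w)=\alpha\big(w(z_j)-w(z_k)\big)+c_ja_j-c_ka_k.
\]
These terms cancel around the vertex, which proves the claim.

Write $a^v=p+iq$ and $a^w=r+is$. The imaginary part of the claim reads $\omega(p,s)+\omega(q,r)=0$. Hence $\omega(q+s,p-r)=\omega(r,s)-\omega(p,q)$.
\end{proof}

\subsection{Motions of the points}

\begin{proposition}\label{P-pos}
Let $W$ be filling and let $v$ be an invariant jet field on $W$.
\begin{itemize}
\item[$\langle a\rangle$] If $W'\subset W$ is filling, then $\cH_W(v)\ge\cH_{W'}(v)$.
\item[$\langle b\rangle$] $\cH_W(v)\ge0$.
\item[$\langle c\rangle$] If $\cH_W(v)=0$, then all values of $v$ vanish.
\end{itemize}
\end{proposition}

\begin{proof}
Passing to a finite cover multiplies $\cH$ by the degree. Since $\Gamma$ is residually finite, we may choose a cover whose group $\Gamma'$ has arbitrarily large minimal displacement.

$\langle a\rangle$ Choose the displacement much larger than the diameters of the $W'$-empty disks. Insert the missing $\Gamma'$-orbits one at a time. The insertions of different points of one orbit then do not interact, and each is the usual insertion step of Bowyer and Watson \cite{Wa}, which we recall.

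Let $W_1$ be the current set and $z$ the new point. The \emph{cavity} of $z$ consists of the faces of $W_1$ whose disks contain $z$. These faces disappear and the others survive. A disk through $z$ and two vertices $a,b$, which is empty for $W_1$, is the disk of a leaf or a face of $W_1$. Such a disk occurs among the leaves of the crescent $ab$ precisely when $z$ is in the disk of exactly one of the two adjacent faces. (If $z$ is on the circle of the other face, the triangle $zab$ is attached to that face.) So a new Delaunay triangulation is obtained by replacing the cavity with the cone from $z$ over its boundary. Summing over the triangles $T$ of the cavity, we get
\begin{equation}\label{E-insert}
\cH_{W_1\cup\Gamma'z}(v)-\cH_{W_1}(v)=\sum_T\Delta(T,z)\ge0 .
\end{equation}

$\langle b\rangle$ By continuity we may assume that $\sigma=\Gr_{t\gamma}Y$ is thin. Since $\gamma$ is nonseparating, there is a homomorphism $\Gamma\to\mathbb Z/d$ sending it to a generator. In the corresponding cover, with group $\Gamma_d$, the preimage of $\gamma$ is connected. Fix $z_0\in W$. Let $v_d$ be zero on $\Gamma_dz_0$ and equal to $v$ elsewhere. Only the triangles at one vertex of the cover are affected, so in this cover
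\[
\cH_W(v_d)=d\cdot\cH_W(v)+O(1),
\]
where $\cH_W(v)$ is computed on $S$. The set $\Gamma_dz_0$ is filling by Lemma \ref{L-thin}. Hence $\langle a\rangle$ gives $\cH_W(v_d)\ge\cH_{\Gamma_dz_0}(0)=0$. Divide by $d$ and let $d\to\infty$.

$\langle c\rangle$ Let $R$ bound the diameters of the empty disks. Take $\Gamma'$ with displacement much larger than $R$. Fix $z\in W$ and put $W'=W\setminus\Gamma'z$.

The $W'$-empty disks have diameter at most $2R$. Otherwise one of them contains a disk $D$ with $2R<\diam D\le3R$. This disk contains exactly one point $z'$ of $W$. Every other point of $D$ lies in a subdisk with $z'$ on its boundary, and this subdisk is $W$-empty. So all of $D$ is within $R$ of $z'$, a contradiction.

Thus $W'$ is filling. By $\langle b\rangle$ and (\ref{E-insert}), $\cH_{W'}(v)=0$ and all the terms $\Delta(T,z)$ vanish. The cavity of $z$ is connected through edges, by Lemma \ref{L-tiling}$\langle b\rangle$. By Lemma \ref{L-tetra}, a single M\"obius field $M_z$ has the same value as $v$ at $z$ and at all vertices of the cavity. These vertices include the neighbors of $z$ in the Delaunay decomposition of $W$.

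Let $y$ be such a neighbor. Let $y'$ be adjacent to $y$ on a face of the cavity. The preceding argument applies to $W'$ at $y$. It gives a M\"obius field which agrees with $v$ at $y$ and at its neighbors in $W'$. Among these are $y'$ and all neighbors of $y$ in $W$ except $z$. There are at least two of the latter, by \textbf{(A1)} and $\theta_e<\pi$. So this field is $M_y$. Now $M_y$ and $M_z$ agree at $z,y,y'$, and hence coincide.

Consequently all the $M_z$ are equal to one invariant M\"obius field. It descends to a holomorphic vector field on a closed surface of genus greater than one, so it is zero.
\end{proof}

\subsection{Changes of the projective structure}
Vary $\sigma$ while keeping $X(\sigma)$ fixed. The variation of $\dev$ is a quasi-invariant holomorphic vector field $w$ on $\tS$. In projective coordinates $w'''=\phi$, where $\phi$ is the variation of the Schwarzian derivative, a holomorphic quadratic differential on $X(\sigma)$. The variation of $\sigma$ is zero if and only if $\phi=0$.

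\begin{proposition}\label{P-neg}
For every filling set $W$,
\[
\cH_W(w)\le-\sum_{P}\int_P|\phi|^2\rho_P^{-2}\,dx\,dy .
\]
Here $P$ runs over the faces in $S$, and $\rho_P$ is the Poincar\'e density of the disk of $P$.
\end{proposition}

The proof is in Appendix 1.

\section{Proofs of main results}

\subsection{Ideal circle patterns}
Fix a free $\Gamma$-set with $k\geq1$ orbits. A \textbf{configuration} is a projective structure together with an equivariant injection of this set into $\tS$, with image $W$. The configurations form a manifold of dimension $12g-12+2k$. Let $\cM$ be the open subset where $W$ is filling. Let $\cM(\tau)\subset\cM$ be the subset where the labeled triangulation $\tau$ is Delaunay. The sets $\cM(\tau)$ form a locally finite closed cover of $\cM$. We consider only the nonempty ones.

\begin{proposition}\label{P-cover}
The map $(X,\theta):\cM(\tau)\to T(S)\times\cA(\tau)$ is a finite covering. The hyperbolic configurations in $\cM(\tau)$ form a connected set.
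\end{proposition}

\begin{proof}
\textbf{\textsl{Local part.}} Near a point of $\cM(\tau)$, the arguments of the cross ratios extend $\theta$ to a smooth function on the manifold of configurations. It takes values in the affine space defined by \textbf{(A1)}. The $k$ equations \textbf{(A1)} are independent, because $\tau$ is connected and has an odd cycle. So this affine space has dimension $6g-6+2k$, and $(X,\theta)$ is a map between manifolds of equal dimension.

A vector in the kernel of its differential consists of a variation $w$ as in Proposition \ref{P-neg} and invariant velocities $v$ of the points. Extend $v$ to an invariant jet field. The developed points move with velocity $u=v+w$. Since the angles are stationary, every $x_e(a^u)$ is real. By (\ref{E-shear}) and Lemma \ref{L-identity},
\[
\cH_W(w)=\cH_W(v).
\]
Propositions \ref{P-pos} and \ref{P-neg} now give $\phi=0$ and $v=0$. So $(X,\theta)$ is a local diffeomorphism. Nearby configurations with all $\theta_e\ge0$ belong to $\cM(\tau)$, by Lemma \ref{L-tiling}. Hence the map in the statement is a local homeomorphism.

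\textbf{\textsl{Properness.}} Take a sequence in $\cM(\tau)$ with $(X_n,\theta_n)\to(X,\theta)\in T(S)\times\cA(\tau)$. We pass to subsequences freely. The disks of the triangles provide the chains required in Lemma \ref{L-bound}, so $\sigma_n$ converges.

The edges with $\theta_e>0$ form a connected graph in $\tS$, and their endpoints stay at bounded distance by Lemma \ref{L-length}. Thus any two given vertices stay at bounded distance. In particular each element of $\Gamma$ moves a given vertex a bounded distance, which confines the vertex to a compact subset of $\mathbb D$. So all vertices converge.

Let $A$ be the set of vertices tending to a point $p$. It is finite, since it contains at most one vertex of each orbit. Lemma \ref{L-sector} gives $\theta(\partial A)\le2\pi$, so $A$ has at most one element by \textbf{(A2)}. The limit is therefore a configuration. By Lemma \ref{L-disks}, the disks of the triangles converge to disks, and the triangles and crescents converge to a tiling. Merge the triangles across the edges with $\theta_e=0$. Lemma \ref{L-tiling} shows that the limit lies in $\cM(\tau)$.

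A proper local homeomorphism onto a convex base is a finite covering, so the first assertion follows.

\textbf{\textsl{Hyperbolic configurations.}} By the theorem of Bobenko--Springborn, $\theta$ maps them bijectively onto $\cA(\tau)$. This bijection is proper. Indeed, Lemma \ref{L-length} holds with $M=0$ for all hyperbolic structures. So if $\theta_n$ converges in $\cA(\tau)$, then each element of $\Gamma$ moves a given vertex a bounded distance, and $X_n$ stays in a compact subset of $T(S)$. Now use the properness just proved. The bijection is thus a homeomorphism.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T-ideal}}]
The base $T(S)\times\cA(\tau)$ is contractible, so $\cM(\tau)$ is a disjoint union of sheets homeomorphic to it. Exactly one sheet contains hyperbolic configurations.

Call a configuration in $\cM$ \emph{good} if it can be joined to a hyperbolic one by a path along which the Delaunay decomposition and its angles are constant. The good configurations in $\cM(\tau)$ are precisely those in this one sheet. Hence both the good set and its complement are locally finite unions of closed sets. So goodness is constant on the components of $\cM$.

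Any configuration in $\cM$ can be moved, within $\cM$, to one whose structure $\Gr_{t\gamma}Y$ is thin. Follow the path $\Gr_{s\gamma}Y$ from $s=t$ to $s=0$, carrying the points along in any continuous way. By Lemma \ref{L-thin} this path stays in $\cM$, and it ends at a hyperbolic configuration. Therefore every configuration is good, and each $\cM(\tau)$ has a single sheet.

Finally, given $(G,\Theta)$, let $\tau$ be a Delaunay triangulation of the Bobenko--Springborn pattern and let $\theta$ be its angles. The ideal patterns of type $(G,\Theta)$ form the part of $\cM(\tau)$ over $T(S)\times\{\theta\}$. Its projection to $T(S)$ is a bijective local diffeomorphism.
\end{proof}

\subsection{Circle patterns with interstices}
Consider a pattern of type $(G,\Theta)$, and let $K$ be the union of its interstices. By Lemma \ref{L-disks}$\langle a\rangle$, the two corners belonging to an edge $ij$ make up $\partial D_i\cap\partial D_j$. So $\partial D_i$ consists of sides of interstices, alternating with arcs inside the adjacent disks or with points of tangency. The set $\tS\setminus K$ is tiled by the cores of the $D_i$ and by one crescent of angle $\pi-\Theta(e)$ for each edge with $\Theta(e)>0$. Conversely, by Lemma \ref{L-tiling}, any such tiling of $\tS$ by polygons, cores and crescents comes from a pattern.

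A \textbf{sample} is a union $W\subset K$ of finitely many orbits which contains all corners and at least one further point of each side. For the set $W$, each $D_i$ is the disk of a face, and the crescents above are still unions of cores. What remains of $\tS\setminus W$ splits into relatively compact regions $I_f^+$. Here $I_f^+$ consists of $I_f$ and of the caps cut off from the adjacent disks by the geodesics joining consecutive sample points. By Theorem \ref{T-KP}, every other core lies in one $I_f^+$, so its ideal points belong to $W\cap I_f$. In particular, every sample is filling.

This already gives the necessity of \textbf{(Z)}. Let $A$ be the set of sample points in the interstices enclosed by a simple closed path $e_1,\dots,e_s$. A Delaunay edge leaving $A$ is either the crescent of some $e_l$, or starts on the outer side of a point of tangency belonging to some $e_l$. The angles on one side of a point of tangency add up to $\pi$. By \textbf{(A2)},
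\[
2\pi<\theta(\partial A)\le\sum_{l}\big(\pi-\Theta(e_l)\big).
\]

Let $\cA(G)$ be the convex set of functions satisfying \textbf{(Z)}. We assume that it is nonempty, and then it contains $0$. Let $\cC(G)$ be the union of the spaces $\cC(G,\Theta)$, $\Theta\in\cA(G)$. It lies in the manifold $\mathcal N$ of projective structures equipped with an equivariant family of bounded disks indexed by $\widetilde V$. Consider
\[
\Pi=(X,\Theta,\mathbf t):\cC(G)\longrightarrow T(S)\times\cA(G)\times T(G).
\]

\begin{proposition}\label{P-local}
$\Pi$ is a local homeomorphism. Each $\cC(G,\Theta)$ is a submanifold of $\mathcal N$, on which $(X,\mathbf t)$ is a local diffeomorphism.
\end{proposition}

\begin{proof}
The inversive products of adjacent circles extend $\cos\Theta$ smoothly to $\mathcal N$. By Lemma \ref{L-polygon} in Appendix 2, $\mathbf t$ also extends smoothly to a neighborhood of the given pattern. The nearby points of $\mathcal N$ whose inversive products are at most $1$ are patterns, because the tiling persists. Euler's formula gives
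\[
\dim\mathcal N=12g-12+3|V|=(6g-6)+|E|+(2|E|-3|F|).
\]
It therefore suffices to show that a tangent vector which fixes $X$, $\cos\Theta$ and $\mathbf t$ is zero.

Let $w$ be the variation of $\dev$, with $w'''=\phi$. Parametrize each developed interstice conformally by a half-plane, with stationary preimages of the corners. The variation of this parametrization is a holomorphic vector field $u$ on the interstice. The field $v=u-w$ is the velocity of the interstice in the fixed Riemann surface, so it is invariant.

By Lemma \ref{L-regular}, $u$, $u'$ and $u''$ extend continuously to each closed interstice. At a point of tangency the two interstices give the same $1$-jet. Indeed, by that lemma the two jets differ by the jet of a M\"obius field which preserves both circles, and such a field has a double zero at the point of tangency. Thus $u,v,w$ define jet fields on every sample.

Fix a sample $W_0$. Choose samples $W_\varepsilon\supset W_0$ with $O(\varepsilon^{-2})$ orbits, which are $\varepsilon$-dense in every interstice and in every side. We apply Lemma \ref{L-identity} to $W_\varepsilon$. There are two kinds of triangles.

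$(\textrm{I})$ The triangle lies in the face of some $D_i$. Normalize $\partial D_i$ to be the real line, and subtract from $u$ a M\"obius field which moves this circle as the deformation does. Then $u$ and $u'$ are real along the sides on $\partial D_i$. So $a^u$ is real on the edges of the triangle, which contributes nothing to the right-hand side of Lemma \ref{L-identity}.

$(\textrm{II})$ The triangle lies in some $I_f^+$. Every point of one of its geodesic sides is within $O(\varepsilon)$ of $W_\varepsilon$. Its developed image is therefore within spherical distance $O(\varepsilon)$ of the boundary of the corresponding empty disk. The spherical length of a geodesic of a round disk is at most a universal multiple of its greatest distance from the boundary. So the sides have length $O(\varepsilon)$.

As the inner angles of $I_f$ are less than $\pi$, two vertices $z_1,z_2$ of the triangle are joined in $I_f$ by a path of length $O(|z_1-z_2|)$. Along this path,
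\[
a^u_{12}=\frac{1}{2(z_1-z_2)}\int_{z_1}^{z_2}(2z-z_1-z_2)\big(u''(z)-u''(z_1)\big)\,dz=o(\varepsilon),
\]
uniformly over the triangles. The same estimate holds for $v$ and $w$. So each of these $O(\varepsilon^{-2})$ triangles contributes $o(\varepsilon^2)$.

We conclude that $\cH_{W_\varepsilon}(w)-\cH_{W_\varepsilon}(v)\to0$. Let $P_i$ be the face of $W_0$ in $D_i$. It is contained in the corresponding face of $W_\varepsilon$. Propositions \ref{P-pos} and \ref{P-neg} give
\[
0\le\cH_{W_0}(v)+\sum_{i\in V}\int_{P_i}|\phi|^2\rho_{P_i}^{-2}\,dx\,dy\le\cH_{W_\varepsilon}(v)-\cH_{W_\varepsilon}(w)\longrightarrow0 .
\]
Hence $\phi=0$, and $v$ vanishes on $W_0$. Each circle carries at least three points of $W_0$, so all circles are stationary.
\end{proof}

\begin{proposition}\label{P-proper}
$\Pi$ is proper.
\end{proposition}

\begin{proof}
Suppose that $(X_n,\Theta_n,\mathbf t_n)$ converges to $(X,\Theta,\mathbf t)$, with $\Theta\in\cA(G)$. We pass to subsequences freely. By Lemma \ref{L-bound}, $\sigma_n$ converges.

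Let $F_{f,n}$ be equivariantly chosen conformal maps from the upper half-plane onto the interstices, such that the preimages of the corners converge to distinct points. In each interval between them fix a point, and call its image a \emph{side point}. The side points divide the sides into half-sides. A half-side on $\partial D_i$ and the geodesic of $D_i$ with the same endpoints bound a tame crescent of angle $\pi/2$. These crescents and the crescents of the edges have disjoint interiors. Their angles are bounded below, and they connect all corners and side points. As in Proposition \ref{P-cover}, Lemma \ref{L-length} implies that all corners and side points converge in $\mathbb D$.

Put $\Phi_{f,n}=\dev_n\circ F_{f,n}$. Since $F_{f,n}$ is univalent with values in $\mathbb D$, the Kraus--Nehari bound and the Schwarz lemma bound the Schwarzian derivative of $\Phi_{f,n}$ locally uniformly. By Appendix 2, there are M\"obius maps $M_{f,n}$ such that $M_{f,n}^{-1}\circ\Phi_{f,n}$ converges, uniformly on the closed half-plane, to a circular polygon with the angles $\Theta$.

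By reflection into the adjacent disks, the maps $F_{f,n}$ extend to a fixed neighborhood of the open sides. Montel's theorem leaves two cases for each face $f$.
\begin{itemize}
\item[$(i)$] $F_{f,n}$ tends to a constant $p$. Then all side points of $f$ tend to $p$, and we say that $f$ \emph{collapses} to $p$.
\item[$(ii)$] The limit is not constant. Then $M_{f,n}$ converges. The two ends of each half-side have distinct limits, since their developed images do.
\end{itemize}

Suppose that some face collapses to $p$. Let $A$ be the finite set of all faces which do so. Consider an edge $e$ between $f\in A$ and $f'\notin A$. Let $a$ and $b$ be the corners of $I_f$ and $I_{f'}$ belonging to $e$.
\begin{itemize}
\item If $a\not\to p$, take the two half-side crescents of $f$ at $a$.
\item If $a\to p$ and $b\not\to p$, take the crescent of $e$.
\item If $a,b\to p$, take the two half-side crescents of $f'$ at $b$. Their other vertices do not tend to $p$, in either case $(i)$ or $(ii)$ for $f'$.
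\end{itemize}
In each case we get crescents with exactly one vertex tending to $p$, and with total limiting angle at least $\pi-\Theta(e)$. Different edges give different crescents. By Lemma \ref{L-sector},
\[
\sum_{e\in\partial A}\big(\pi-\Theta(e)\big)\le2\pi .
\]
The outer boundary of an edge-connected component of $A$ is then a simple closed path which violates \textbf{(Z)}. Note that this path projects to a pseudo-Jordan path. Indeed, $A$ is disjoint from its translates, so the region enclosed by the path and a translate of it are disjoint or nested, and they cannot be nested.

So every face is in case $(ii)$. The maps $\Phi_{f,n}$ converge uniformly on the closed half-plane. So do the maps $F_{f,n}$, because the corners converge. All developed circles converge to circles, and the disks converge by Lemma \ref{L-disks}. Adjacent limit circles are distinct and meet at the angle $\Theta(e)$. Hence the interstices, cores and crescents converge to a tiling, which gives a pattern of type $(G,\Theta)$.
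\end{proof}

\begin{proposition}\label{P-conn}
$\cC(G,0)$ is nonempty and connected.
\end{proposition}

\begin{proof}
By Theorem \ref{T-Zhou}, the hyperbolic packings map bijectively onto $T(G)$. For these packings Lemma \ref{L-length}, applied to the half-side crescents, confines $X$ to a compact subset of $T(S)$. By Proposition \ref{P-proper} the bijection is proper, and hence a homeomorphism. So the hyperbolic packings form a nonempty connected set. It remains to join an arbitrary packing to a hyperbolic one.

We choose a sample on the circles as follows. Place a point of tangency at $\infty$, with the two circles $\im z=0$ and $\im z=1$. For large $L$, mark the four points of the circles with $\re z=\pm L$, and mark no other finite point with $|\re z|>L$. Do this equivariantly at all points of tangency. The remaining closed arcs are pairwise disjoint, and we subdivide them very finely. Now let $a,b$ be consecutive sample points on some $\partial D_i$. The disk orthogonal to $\partial D_i$ which meets it in the arc $ab$ is empty: it is either very small or one of the disks $\pm\re z>L$. Therefore all edges of the faces of the $D_i$ have Delaunay angle at least $\pi/2$. No two of these faces share an edge.

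By Theorem \ref{T-ideal}, this Delaunay decomposition can be deformed with constant angles to a hyperbolic one. Throughout the deformation, each disk $D_i$ is covered by its own face and the crescents adjacent to that face, because their angles are at least $\pi/2$. So the disks $D_i$ remain disjoint, and their closures meet only at the common vertices of their faces, where they are tangent. They form a path in $\cC(G,0)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T-main}}]
The necessity of \textbf{(Z)} was shown above. By Propositions \ref{P-local} and \ref{P-proper}, $\Pi$ is a finite covering of a contractible space, and hence a trivial covering. Its number of sheets equals the number of components of $\cC(G,0)$. By Proposition \ref{P-conn}, this number is one. So $(X,\mathbf t)$ is bijective on each $\cC(G,\Theta)$, and it is a diffeomorphism by Proposition \ref{P-local}.
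\end{proof}

\section{Appendix 1: the negativity estimate}

\begin{proof}[\textbf{Proof of Proposition \ref{P-neg}}]
Let $T=(z_1,z_2,z_3)$ be a Delaunay triangle, realized as an ideal triangle in its disk. Take this disk to be the upper half-plane. Subtract a M\"obius field from $w$ so that it vanishes at the three vertices, and put $b_j=w'(z_j)$. Then $a^w_{jk}=-(b_j+b_k)/2$, and therefore
\begin{equation}\label{E-b}
4\,\cH_T(a^w)=\im\big(\bar b_1b_2+\bar b_2b_3+\bar b_3b_1\big).
\end{equation}

Let $p_z(\xi)=w(z)+w'(z)(\xi-z)+\frac12w''(z)(\xi-z)^2$ be the M\"obius field osculating $w$ at $z$. The $1$-form
\[
\beta=\overline{p_z(\bar z)}\,\phi(z)\,dz
\]
does not depend on the identification of the disk with the half-plane, and it is smooth up to the boundary circle. Since $\partial_z\,p_z(\bar z)=\frac12(\bar z-z)^2\phi$, we have $d\beta=-4iy^2|\phi|^2dx\wedge dy$. Hence
\begin{equation}\label{E-Stokes}
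\im\int_{\partial T}\beta=-4\int_Ty^2|\phi|^2\,dx\,dy.
\end{equation}

To compute the integral over the side $e=(z_1,z_2)$, normalize $z_1=0$ and $z_2=\infty$. Write $z=ie^\zeta$ and $w=zU(\zeta)$. The side is the real $\zeta$-axis, and the adjacent crescent is the strip $-\theta_e\le\im\zeta\le0$. In this strip $U(-\infty)=b_1$ and $U(+\infty)=-b_2$, and the derivatives of $U$ decay exponentially. On the side we have $\bar z=-z$, so
\[
p_z(\bar z)=z(2U''-U),\qquad\phi=z^{-2}(U'''-U'),
\]
and
\[
\beta=-\overline{(2U''-U)}\,(U'''-U')\,d\zeta .
\]
Put $U_0=U-\frac12\big(U(-\infty)+U(+\infty)\big)$ and
\[
J_e(s)=\im\int_{\im\zeta=s}\Big(2\,\overline{U''}U'''+3\,\overline{U'}U''+\overline{U_0}\,U'\Big)\,d\zeta .
\]
Integration by parts gives
\[
\im\int_e\beta=-J_e(0)+\im(\bar b_1b_2).
\]
Together with (\ref{E-b}) and (\ref{E-Stokes}), this yields
\begin{equation}\label{E-T}
4\,\cH_T(a^w)=-4\int_Ty^2|\phi|^2\,dx\,dy+\sum_{e\subset\partial T}J_e(0).
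\end{equation}

For the triangle on the other side of $e$, the normalized field differs from $w$ by a multiple of $z\,\partial_z$. This adds a constant to $U$ and leaves $U_0$ unchanged. The coordinate for that triangle is $-\zeta-i\theta_e$. So its term for $e$ in (\ref{E-T}) is $-J_e(-\theta_e)$.

For each of the holomorphic functions $f=U_0,U',U''$, an integration by parts gives
\[
\frac{d}{ds}\,\im\int_{\im\zeta=s}\bar ff'\,d\zeta=-2\int_{\im\zeta=s}|f'|^2\,d\zeta\le0 .
\]
Therefore $J_e(0)-J_e(-\theta_e)\le0$. Summing (\ref{E-T}) over all triangles in $S$ finishes the proof.
\end{proof}

\section{Appendix 2: circular polygons}

We recall some classical facts; see \cite[Chap.~V]{Ne}. Let $\Phi$ parametrize a developed interstice with inner angles $\pi\alpha_j\in[0,\pi)$, $1\le j\le m$, conformally by the upper half-plane. Its Schwarzian derivative is
\[
\sum_{j=1}^m\Big(\frac{1-\alpha_j^2}{2(\zeta-t_j)^2}+\frac{\beta_j}{\zeta-t_j}\Big).
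\]
The $t_j$ and $\beta_j$ are real, and the $\beta_j$ satisfy three linear equations expressing regularity at infinity. We fix three of the $t_j$. The others are coordinates for the conformal structure of the polygon. Near $t_j$, with $\xi=\zeta-t_j$,
\begin{equation}\label{E-normal}
\Phi=M\big(\xi^{\alpha_j}e^{h(\xi)}\big)\quad(\alpha_j>0),\qquad\Phi=M\big(\log\xi+h(\xi)\big)\quad(\alpha_j=0).
\end{equation}
Here $M$ is a M\"obius map, and $h$ is holomorphic, real on the real axis, and vanishes at $0$. For fixed $\alpha_j$, both can be chosen to depend smoothly on the other parameters.

A local bound on the Schwarzian derivative bounds the $\beta_j$, provided that the $t_j$ stay apart. If all the parameters converge and $\Phi$ is normalized at an interior point, then $\Phi$ converges uniformly on the closed half-plane in the spherical metric. This includes the case $\alpha_j\to0$. There the Frobenius series give $h=O(\alpha_j)$, and one uses the local solution $(\xi^{\alpha_j}e^{h}-1)/\alpha_j$.

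The map $\Phi$ depends on $3m$ real parameters. These are the $m$ numbers $s_j=\alpha_j^2$, then $m-3$ of the $t_j$, then $m-3$ of the $\beta_j$, and a M\"obius map. The $m$ oriented circles containing the sides depend analytically on these parameters, also for small negative $s_j$. Consecutive circles have inversive product $\cos(\pi\sqrt{s_j})$.

\begin{lemma}\label{L-polygon}
Where all $s_j\in[0,1)$, the map from these parameters to the $m$ circles is a local diffeomorphism.
\end{lemma}

\begin{proof}
Both sides have dimension $3m$. Suppose that the circles are stationary to first order. The function $\cos(\pi\sqrt s)$ has nonzero derivative on $[0,1)$, so $\dot s_j=0$. The vector field $\dot\Phi/\Phi'$ is holomorphic on the half-plane and real on its boundary.

In (\ref{E-normal}), the field $M^{-1}\dot M$ preserves the two model lines. So it is a real multiple of $z\,\partial_z$ if $\alpha_j>0$, and of $\partial_z$ if $\alpha_j=0$. It follows that $\dot\Phi/\Phi'$ extends holomorphically to $t_j$, with value $-\dot t_j$. By reflection it is a M\"obius field. It vanishes at three points, so it is zero, and all parameters are stationary.
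\end{proof}

\begin{lemma}\label{L-regular}
Consider a variation with $\dot s_j=\dot t_j=0$ for all $j$, and let $u=\dot\Phi\circ\Phi^{-1}$. Then $u,u',u''$ extend continuously to the closed polygon. At a corner, $u$ has the same $1$-jet as a M\"obius field which induces the variation of both circles through that corner.
\end{lemma}

\begin{proof}
On the open sides use the reflection principle. At a corner, subtract the M\"obius field given by $\dot M$ in (\ref{E-normal}). If $\alpha_j>0$, the remainder in the coordinate $z=M^{-1}\circ\Phi$ is $z\,k(z^{1/\alpha_j})\,\partial_z$, where $k$ is holomorphic and $k(0)=0$. If $\alpha_j=0$, it is $k(e^z)\,\partial_z$, in a half-strip where $\re z\to-\infty$, and the local coordinate at the corner is $1/z$. Since $1/\alpha_j>1$ in the first case, in both cases the remainder and its first two derivatives tend to zero at the corner.
\end{proof}

\end{document}
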